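\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}

\begin{document}

\begin{center}
{\large\textbf{A two-sided Makarov type law for Riesz balayage\\ and minimum energy problems on planar continua}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{12pt}

{\footnotesize\noindent\textbf{Abstract.}
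For the Riesz kernel $|x-x'|^{\alpha-2}$ on $\R^2$, $1<\alpha<2$, we determine how the $\alpha$-harmonic measure and the equilibrium measure are distributed on an arbitrary continuum $A$. We do the same for the solution to the Gauss variational problem in the field of an attracting charge lying off $A$. If $\mu$ is any of these measures, then for $\mu$-almost every $x$ and all $r\leqslant1$,
\[M_x^{-1}\,r\,e^{-CJ(x,r)}\leqslant\mu(D(x,r))\leqslant M_x\,r\,e^{-cJ(x,r)},\qquad J(x,r):=\int_r^1\beta_A(x,\tau)^2\,\frac{d\tau}{\tau}.\]
Here $\beta_A$ are Jones's flatness numbers, and $c,C>0$ depend only on $\alpha$. Thus the local dimension of $\mu$ exceeds $1$ by an amount comparable to the mean of $\beta_A^2$ over the scales. The linear density of $\mu$ exists $\mu$-almost everywhere and, up to a $\mu$-null set, is positive exactly at the tangent points of $A$. On every uniformly wiggly continuum, such as the von Koch curve, the dimension of $\mu$ is strictly greater than $1$, in contrast with Makarov's theorem for $\alpha=2$. The upper bound comes from a covering estimate which is uniform over all continua.\par}

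\vspace{6pt}

{\footnotesize\noindent 2020 Mathematics Subject Classification: Primary 31C15; Secondary 28A75, 30C85.

\noindent Key words: Riesz balayage; $\alpha$-harmonic measure; Gauss variational problem; Jones's square function; dimension of a measure.\par}

\section{Introduction and statement of the problem}

Fix $\alpha\in(1,2)$. We study the fine structure of the measures that solve minimum energy problems for the Riesz kernel $\kappa_\alpha(x,x'):=|x-x'|^{\alpha-2}$ on $\R^2$.

Our notation follows Zorii \cite{Z}; for the background see \cite{BHS,L}. Let $\mathfrak M^+$ be the cone of positive Radon measures $\mu$ on $\R^2$ whose \emph{potential} $U^\mu:=\int\kappa_\alpha(\cdot,x')\,d\mu(x')$ is not identically infinite. Let $\mathcal E^+$ consist of those of finite \emph{energy} $I(\mu):=\int U^\mu\,d\mu$. For a closed set $A$, we write $\zeta^A$ for the \emph{balayage} of $\zeta\in\mathfrak M^+$ onto $A$, and $c(A)$ for the \emph{capacity} of $A$. If $c(A)<\infty$, then $\gamma_A$ is the \emph{equilibrium measure}, of total mass $c(A)$.

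The balayage $\varepsilon_z^A$ of the unit Dirac measure at $z\in A^c:=\R^2\setminus A$ is the \emph{$\alpha$-harmonic measure}. It is the distribution of the point at which the isotropic $\alpha$-stable process, started at $z$, first hits $A$.

Given an \emph{external field} $f:=-U^\omega$, where $\omega\in\mathfrak M^+$, the \emph{Gauss variational problem} asks for a probability measure $\lambda_{A,f}\in\mathcal E^+$ on $A$ that minimizes $I(\mu)+2\int f\,d\mu$. Extending work of Dragnev, Orive, Saff, and Wielonsky \cite{DOSW}, Zorii proved the following (see \cite[Theorems~1.2, 2.6, 2.10]{Z}, cf.\ also \cite{Z2}). Here ``n.e.'' means outside a set of inner capacity zero.

\begin{theorem}\label{th-Z}
Let $A$ be closed, $c(A)>0$, and $\omega^A\in\mathcal E^+$. Then $\lambda_{A,f}$ exists if and only if $c(A)<\infty$ or $\omega^A(\R^2)\geqslant1$. In that case there is a constant $c_{A,f}$ such that
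\begin{equation}\label{frost}
U^{\lambda_{A,f}}-U^\omega\geqslant c_{A,f}\quad\text{n.e.\ on $A$, with equality $\lambda_{A,f}$-a.e.}
\end{equation}
If $\omega^A(\R^2)>1$, then $c_{A,f}<0$. Otherwise $\lambda_{A,f}=\omega^A+c_{A,f}\gamma_A$, the last term being absent when $c(A)=\infty$.
\end{theorem}

The support of $\lambda_{A,f}$ is also examined in \cite{Z}, and it is often the whole of $A$. On an irregular conductor, however, the support says little about where the charge lies. Writing $D(x,r)$ for the open disc with center $x$ and radius $r$, we therefore ask the following.

\begin{problem}\label{pr}
Let $\mu$ be one of $\varepsilon_z^A$, $\gamma_A$, $\lambda_{A,f}$. Can the size of $\mu(D(x,r))$ at $\mu$-typical points $x$, and hence the dimension of $\mu$, be read off from the geometry of $A$?
\end{problem}

For the logarithmic kernel, which corresponds to $\alpha=2$, and for connected $A$, this is a classical subject. By the theorem of F.~and M.~Riesz, harmonic measure on a rectifiable curve is absolutely continuous with respect to the length measure $\cH^1$. Lavrentiev showed that this can fail on other curves. Makarov \cite{Mak} proved that the dimension of harmonic measure is nevertheless always exactly $1$, and the theorems of McMillan, Makarov, and Pommerenke identify its absolutely continuous and singular parts (see \cite[Chapters~VI, VIII]{GM}).

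Those proofs depend on conformal invariance, which Riesz balayage lacks. We solve Problem~\ref{pr} for all connected $A$ and all $\alpha\in(1,2)$. The answer differs from the classical one: the dimension of $\mu$ detects the roughness of the conductor.

\section{Main results}\label{sec-main}

$\bullet$ The following hypothesis is in force throughout.
\begin{itemize}
\item[$(\mathcal C)$] The set $A\subsetneq\R^2$ is closed and has more than one point, and its closure in the Riemann sphere is connected.
\end{itemize}
Thus $A$ may be unbounded or have positive area, and $A^c$ may have infinitely many components.

$\bullet$ Unless stated otherwise, $c$, $C$, and the constants implied by $\lesssim$ and $\asymp$ are positive and depend only on $\alpha$.

For $F\subset\R^2$ and $x\in F$, the \emph{flatness numbers} of Jones \cite{J} are
\[\beta_F(x,r):=\frac1r\,\inf_\ell\,\sup_{x'\in F\cap D(x,r)}\dist(x',\ell)\in[0,1],\]
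where $\ell$ ranges over all straight lines. We put $\beta:=\beta_A$ and
\[J(x,r):=\int_r^1\beta(x,\tau)^2\,\frac{d\tau}\tau,\qquad x\in A,\quad0\leqslant r\leqslant1.\]

\subsection{The two-sided law}

\begin{theorem}\label{th-main}
There are a constant $c_1>0$, depending only on $\alpha$, and an absolute constant $C_1$ with the following property. Let $\mu\in\mathfrak M^+$ satisfy
\begin{equation}\label{ac}
\mu\ll\varepsilon_z^A\quad\text{for some $z\in A^c$}.
\end{equation}
Then for $\mu$-a.e.\ $x$ there exists $M_x\in[1,\infty)$ such that
\begin{equation}\label{law}
M_x^{-1}\,r\,e^{-C_1J(x,r)}\leqslant\mu(D(x,r))\leqslant M_x\,r\,e^{-c_1J(x,r)}\quad\text{for all $r\in(0,1]$}.
\end{equation}
\end{theorem}

The next theorem shows that this covers the measures in Problem~\ref{pr}.

\begin{theorem}\label{th-gauss}
Relation \eqref{ac}, and hence \eqref{law}, holds for each of the following measures:
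\begin{itemize}
\item[(i)] $\omega^A$, where $\omega\in\mathfrak M^+$ and $\omega(A)=0$;
\item[(ii)] $\gamma_A$, if $A$ is bounded;
\item[(iii)] $\lambda_{A,f}$, whenever it exists, where $f=-U^\omega$, $\omega(A)=0$, and $\omega^A\in\mathcal E^+$.
\end{itemize}
\end{theorem}

Taking logarithms in \eqref{law} gives the local dimension.

\begin{corollary}\label{cor-dim}
If $\mu$ satisfies \eqref{ac}, then for $\mu$-a.e.\ $x$,
\[c_1\liminf_{r\to0}\frac{J(x,r)}{\log(1/r)}\leqslant\liminf_{r\to0}\frac{\log\mu(D(x,r))}{\log r}-1\leqslant C_1\liminf_{r\to0}\frac{J(x,r)}{\log(1/r)}.\]
The same holds with $\limsup$ in all three places.
\end{corollary}

\subsection{A uniform covering estimate}
The lower bound in \eqref{law} is a geometric fact, which we deduce from a theorem of Bishop and Jones. The substance of Theorem~\ref{th-main} is the upper bound, and we prove it in the following quantitative form. Put
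\[\delta:=\frac{4-2\alpha}{\alpha+1}\in(0,1).\]

\begin{theorem}\label{th-cover}
Assume that $\dist(z,A)\geqslant1$ and $\diam A\geqslant1$. Then for any finite or countable family of points $x_j\in A$ and radii $r_j\in(0,1]$,
\begin{equation}\label{cover}
\varepsilon_z^A\Bigl(\bigcup_jD(x_j,r_j)\Bigr)\leqslant C\Bigl(\sum_jr_j\,e^{-c_1J(x_j,r_j)}\Bigr)^\delta,
\end{equation}
where $C$ and $c_1>0$ depend only on $\alpha$.
\end{theorem}

\subsection{Tangent points and the linear density}
We call $x\in A$ a \emph{tangent point} if there is a line $\ell\ni x$ such that $\dist(x',\ell)=o(|x'-x|)$ as $A\ni x'\to x$. Let $T$ be the set of all tangent points.

\begin{theorem}\label{th-tan}
Let $\mu$ satisfy \eqref{ac}. Then for $\mu$-a.e.\ $x$, the limit
\[\Theta(x):=\lim_{r\to0}\,\frac{\mu(D(x,r))}{2r}\]
exists and is finite, and
\[\Theta(x)>0\iff J(x,0)<\infty\iff x\in T.\]
Moreover, $\mu|_T\ll\cH^1|_T$, whereas $\mu|_{A\setminus T}$ vanishes on every Borel set of $\sigma$-finite length.
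\end{theorem}

\begin{remark}
The upper bound in \eqref{law} fails for the logarithmic kernel, since harmonic measure need not be absolutely continuous with respect to $\cH^1$. It also fails without connectedness. Indeed, a Cantor set of dimension strictly between $2-\alpha$ and $1$ has positive capacity and zero length.
\end{remark}

\subsection{On the novelty of the above results}
To our knowledge, it has not been shown before that flatness numbers govern Riesz balayage in this way. The closest earlier results known to us are the following.

Bishop and Jones \cite{BJ1} related $\beta$-numbers to conformal maps and characterized the tangent points of a curve by the finiteness of $J$. In \cite{BJ2} they proved that a continuum with $\beta\geqslant\beta_0$ has dimension at least $1+c\beta_0^2$. Corollary~\ref{cor-wig} below gives such a bound for its Riesz equilibrium measure. For the $p$-Laplacian, the dimension of the associated measure in simply connected domains was studied by Bennewitz and Lewis \cite{BL}, who found it to exceed $1$ on certain snowflakes when $p<2$, and by Lewis, Nystr\"om, and Poggi-Corradini \cite{LNP}.

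For the fractional Laplacian, Wu \cite{Wu} studied when $\alpha$-harmonic measure charges the boundary of a domain, and Colombo, Fern\'andez-Real, and Ros-Oton \cite{CFR} obtained a Dahlberg theorem in Lipschitz domains. For the logarithmic kernel in $\R^n$, where conformal maps are likewise unavailable, D\k{a}browski and Orponen \cite{DO} proved absolute continuity of the equilibrium measure on $C^{1,s}$-curves.

Our proof compares the Caffarelli--Silvestre extension \cite{CS} of a Green potential with an explicit function, built from the conformal radius of $A^c$ and the numbers $\beta$. The key step is a weighted positivity inequality, Theorem~\ref{th-pos}. Three of the underlying ideas come from elsewhere. The harmonicity of $\log|\nabla h|$ for planar harmonic $h$ is central in \cite{JW,Mak}. Weighted positivity as a tool for boundary estimates is due to Maz'ya \cite{Maz}. Powers of a regularized distance are used for degenerate operators by David, Feneuil, and Mayboroda \cite{DFM}.

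Section~\ref{sec-prel} lists the known facts that we need. The proofs occupy Sections~\ref{sec-prep} and~\ref{sec-proofs}, and Section~\ref{sec-ap} contains applications.

\section{Preliminaries}\label{sec-prel}

\subsection{On the balayage}\label{sec-bal}
For (a)--(c) below, see \cite[Sections~IV.5, V.1]{L} and \cite{Z3}.

(a) \emph{Regularity.} Every $x\in A$ is $\alpha$-regular. Indeed, by $(\mathcal C)$, the contraction $x'\mapsto|x'-x|$ maps the part of $A$ in any small annulus about $x$ onto a full segment. Contractions do not increase capacity, and segments have positive capacity because $2-\alpha<1$. Hence the Wiener series at $x$ diverges. Consequently, $U^{\zeta^A}=U^\zeta$ everywhere on $A$. Moreover, $U^{\zeta^A}\leqslant U^\zeta$ on $\R^2$ and $\zeta^A(\R^2)\leqslant\zeta(\R^2)$.

(b) \emph{Integral representation and Harnack's inequality.} We have $\zeta^A=\int\varepsilon_x^A\,d\zeta(x)$. For Borel $E$, the function $x\mapsto\varepsilon_x^A(E)$ is nonnegative on $\R^2$ and $\alpha$-harmonic in $A^c$. Therefore all $\varepsilon_x^A$, $x\in A^c$, are mutually absolutely continuous, even if $A^c$ is disconnected. Also $\varepsilon_x^A\asymp\varepsilon_z^A$ if $|x-z|\leqslant\frac12\dist(z,A)$.

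(c) \emph{Kelvin transformation.} Let $A$ be bounded, let $x\mapsto x^*$ be the inversion in a circle centered at $p\in A$, and let $A^*:=(A\setminus\{p\})^*$. Then $A^*$ is unbounded and satisfies $(\mathcal C)$, and $p\notin A^*$. For Borel $E\subset A\setminus\{p\}$ and $z\in A^c$,
\begin{equation}\label{kelvin}
\varepsilon_z^A(E)=\int_{E^*}\frac{|x-p|^{2-\alpha}}{|z-p|^{2-\alpha}}\,d\varepsilon_{z^*}^{A^*}(x^*),\qquad
\gamma_A(E)=\int_{E^*}|x-p|^{2-\alpha}\,d\varepsilon_p^{A^*}(x^*).
\end{equation}
Neither $\varepsilon_z^A$ nor $\gamma_A$ charges $\{p\}$.

(d) \emph{A de La Vall\'ee Poussin theorem} \cite[Section~3.1]{DOSW}. Let $\mu,\nu\in\mathcal E^+$ and $K\in[0,\infty)$. If $U^\nu\leqslant U^\mu+K$ holds $\nu$-a.e., then $\mu\leqslant\nu$ on the set $\{U^\nu=U^\mu+K<\infty\}$.

\subsection{On the extension to $\R^3$}\label{sec-ext}
Write $X=(x,y)\in\R^2\times\R$, and identify $\R^2$ with $\{y=0\}$. Put $\theta:=\alpha-1\in(0,1)$ and
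\[dm:=|y|^{-\theta}\,dx\,dy,\qquad\cD(u,v):=\int\nabla u\cdot\nabla v\,dm.\]
For a vector field $V$ with vertical component $V_y$, the divergence with respect to $m$ is
\[\Div V:=\dv V-\frac\theta y\,V_y.\]
We write $\mathcal L:=\Div\nabla$.

Let $\mathfrak H$ be the completion of $C_c^\infty(\R^3)$ with respect to $\cD$. By Hardy's inequality, $\mathfrak H$ is embedded in $L^2_{\rm loc}(m)$, and hence in $W^{1,2}_{\rm loc}(\R^3)$. In particular, its elements have traces on $\R^2$. Let $\mathfrak H_0$ be the closure of $C_c^\infty(\R^3\setminus A)$ in $\mathfrak H$.

Since $|y|^{-\theta}$ is an $A_2$ weight, the usual Sobolev calculus applies \cite{HKM}. Both spaces are stable under composition with Lipschitz functions vanishing at $0$. Furthermore, $\mathfrak H_0$ contains each element of $\mathfrak H$ whose support is a compact subset of $\R^3\setminus A$.

For $\nu\in\mathcal E^+$, extend the potential by $U^\nu(X):=\int|X-x'|^{\alpha-2}\,d\nu(x')$. By \cite{CS}, $U^\nu(\cdot,y)$ is the convolution of $U^\nu(\cdot,0)$ with a positive Poisson kernel. Moreover, $U^\nu\in\mathfrak H$, and for a certain $k_\alpha>0$,
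\begin{equation}\label{fund}
\cD(U^\nu,\varphi)=k_\alpha\int\varphi\,d\nu\quad\text{for all $\varphi\in C_c^\infty(\R^3)$}.
\end{equation}

\subsection{Two geometric theorems}

\begin{theorem}[Bishop and Jones {\cite{BJ1}, cf.\ \cite[Chapter~X]{GM}}]\label{th-BJ}
Let $F\subset\R^2$ be compact, $\diam F\leqslant1$, and $\int_0^1\beta_F(x,\tau)^2\,d\tau/\tau\leqslant M$ for all $x\in F$. Then $F$ lies on a curve of length at most $C_0e^{C_0M}$, where $C_0\geqslant1$ is absolute.
\end{theorem}

\begin{theorem}[Friesecke, James, and M\"uller {\cite[Theorem~3.1]{FJM}}]\label{th-FJM}
For any disc $D\subset\R^2$ and any $v\in W^{1,2}(D;\R^2)$, there is $O\in SO(2)$ such that
\[\int_D|\nabla v-O|^2\,dx\leqslant C\int_D\dist\bigl(\nabla v,SO(2)\bigr)^2\,dx,\]
where $C$ is absolute.
\end{theorem}

Composing $v$ with a reflection shows that $SO(2)$ may be replaced here by the set $O(2)\setminus SO(2)$ of all reflections.

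\section{Proofs of the main assertions: preparatory results}\label{sec-prep}

Throughout this section, $A$ is \emph{unbounded}. By $(\mathcal C)$, every component of $A^c$ is then simply connected.

\subsection{A conformal distance function}
For each component of $A^c$, choose a conformal map $F$ of the upper half-plane onto it. At the point $x=F(\zeta)$, define
\[\rho:=\operatorname{Im}\zeta\,|F'(\zeta)|,\qquad e:=\frac{iF'(\zeta)}{|F'(\zeta)|},\qquad q:=\nabla\rho-e,\qquad Q:=|q|^2,\]
where $e$ is regarded as a unit vector in $\R^2$. On $A$, put
\[\rho:=0,\qquad e:=q:=0,\qquad Q:=1/2.\]

\begin{lemma}\label{l-conf}
We have $\frac12\dist(\cdot,A)\leqslant\rho\leqslant2\dist(\cdot,A)$ and $Q\leqslant9$. In $A^c$,
\begin{equation}\label{conf}
\dv\frac e\rho=-\frac1{\rho^2},\qquad\dv\frac q\rho=0,\qquad\rho|\nabla e|=|q|.
\end{equation}
The functions $\rho$, $\rho e$, and $\rho q$ are Lipschitz on $\R^2$, and their derivatives vanish a.e.\ on~$A$.
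\end{lemma}

\begin{proof}
The conformal radius at $x$ equals $2\rho(x)$. The bounds on $\rho$ therefore follow from the theorems of Schwarz and Koebe. Bieberbach's inequality for the second coefficient gives $|\nabla\rho|\leqslant2$, so $|q|\leqslant3$.

The function $h:=\operatorname{Im}F^{-1}$ is harmonic, and $\nabla\log h=e/\rho$. Hence
\[\dv(e/\rho)=-|\nabla\log h|^2=-\rho^{-2}.\]
The function $l:=(\log F')\circ F^{-1}$ is holomorphic, and $\log\rho=\log h+\operatorname{Re}l$. Thus $q/\rho=\nabla\operatorname{Re}l$, which has zero divergence. Also $|\nabla e|=|\nabla\operatorname{Im}l|=|q|/\rho$. This proves \eqref{conf}.

Since $|l'|\leqslant3/\rho$, Cauchy's estimate gives $|l''|\lesssim\rho^{-2}$. So $\rho$, $\rho e$, and $\rho q$ have bounded derivatives in $A^c$, and they are $O(\dist(\cdot,A))$. They are therefore Lipschitz on $\R^2$. Finally, the derivative of a Lipschitz function vanishes a.e.\ on its zero set.
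\end{proof}

If $A$ is a line and the maps $F$ are affine, then $Q=0$ a.e.\ and $\rho e$ is affine. The next lemma is a stable version of this observation.

\begin{lemma}\label{l-rig}
For every disc $D$ of radius $r$, there is an affine map $L(x)=\Pi x+x_0$, where $\Pi$ is an orthogonal projection of rank one, such that
\[\int_D|\rho e-L|^2\,dx\lesssim r^2\int_DQ\,dx.\]
\end{lemma}

\begin{proof}
Let $v(x):=2\rho(x)e(x)-x$. In $A^c$, \eqref{conf} gives $\nabla v=2e\otimes e-{\rm Id}+O(|q|)$, and $2e\otimes e-{\rm Id}$ is a reflection. Almost everywhere on $A$, we have $\nabla v=-{\rm Id}$ and $Q=1/2$. In both cases the squared distance from $\nabla v$ to the set of reflections is $\lesssim Q$.

Theorem~\ref{th-FJM} now yields a reflection $2\Pi-{\rm Id}$ such that $\int_D|\nabla(\rho e)-\Pi|^2\,dx\lesssim\int_DQ\,dx$. It remains to apply Poincar\'e's inequality.
\end{proof}

On $\R^3$, define
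\[d(X):=\sqrt{\rho(x)^2+y^2}.\]
Then $\frac12\dist(X,A)\leqslant d(X)\leqslant2\dist(X,A)$. The vector fields
\[P:=\frac\theta{d^2}\,(\rho e,\,y),\qquad B:=\frac\theta{d^2}\,(\rho q,\,0)\]
are locally Lipschitz on $\R^3\setminus A$.

\begin{lemma}\label{l-div}
Almost everywhere in $\R^3$,
\begin{gather}
\nabla\log d^\theta=P+B,\qquad|P|^2=\frac{\theta^2}{d^2},\qquad|B|^2=\frac{\theta^2\rho^2Q}{d^4},\label{PB}\\
\Div(P-B)=-|P|^2-\frac{2\theta y^2Q}{d^4}.\label{div}
\end{gather}
\end{lemma}

\begin{proof}
Relations \eqref{PB} are immediate from the definitions. The vertical component $\theta y/d^2$ of $P-B$ contributes to $\Div(P-B)$ the amount
\begin{equation}\label{vert}
\frac{\theta(1-\theta)}{d^2}-\frac{2\theta y^2}{d^4}.
\end{equation}

For $x\in A^c$, the horizontal part of $P-B$ is $(\theta\rho^2/d^2)\,(e-q)/\rho$. By \eqref{conf} and the equality $\nabla\rho=e+q$, its divergence is
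\[-\frac\theta{d^2}+\frac{2\theta y^2}{d^4}\,(e+q)\cdot(e-q)=-\frac\theta{d^2}+\frac{2\theta y^2}{d^4}\,(1-Q).\]
Adding \eqref{vert} gives \eqref{div}.

For a.e.\ $x\in A$, the horizontal divergence is $0$ and $d=|y|$. So \eqref{vert} equals $-(\theta^2+\theta)/d^2$, which is \eqref{div} with $Q=1/2$.
\end{proof}

\subsection{A Hardy inequality involving the flatness numbers}
For $a\in A$ and $\tau>0$, let $R(a,\tau):=D(a,5\tau)\times(0,5\tau)$. For a Sobolev function $H$, write
\[\Gamma[H]:=|\nabla H|^2+\frac{QH^2}{d^2}.\]

\begin{lemma}\label{l-hardy}
For every $H\in W^{1,2}(R(a,\tau))$,
\[\frac{\beta(a,2\tau)^2}\tau\int_{D(a,5\tau)}\esssup_{0<y<5\tau}H(x,y)^2\,dx\lesssim\int_{R(a,\tau)}\Bigl(\frac y\tau\Bigr)^{1/2}\Gamma[H]\,dx\,dy.\]
\end{lemma}

\begin{proof}
By scaling, we may take $\tau=1$. Denote the integral on the right by $G^2$.

We first estimate $\beta(a,2)$ in terms of $Q$. Let $L_0(x)=\Pi x+x_0$ be given by Lemma~\ref{l-rig} for $D_0:=D(a,5)$, and let $\ell$ be the line $\{\Pi L_0=0\}$. There is $x'\in A$ with $|x'-a|\leqslant2$ such that
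\[2\beta(a,2)\leqslant\dist(x',\ell)=|\Pi L_0(x')|\leqslant|L_0(x')|.\]
For $i\geqslant1$, put $D_i:=D(x',2^{-i})$, and let $L_i$ be given by Lemma~\ref{l-rig} for $D_i$. For $i\geqslant0$, put
\[b_i:=2^i\Bigl(\int_{D_i}Q\,dx\Bigr)^{1/2}\lesssim1.\]
The mean of $|\rho e-L_i|$ over $D_i$ is $\lesssim2^{-i}b_i$. The mean of an affine map over $D_{i+1}$ is its value at $x'$. Hence
\[|L_i(x')-L_{i+1}(x')|\lesssim2^{-i}(b_i+b_{i+1}).\]
Also $L_i(x')\to0$, since $\rho\lesssim2^{-i}$ on $D_i$. Summing over $i$ gives
\begin{equation}\label{beta-b}
\beta(a,2)\lesssim\sum_{i\geqslant0}2^{-i}b_i.
\end{equation}

Next, consider the cylinders
\[R_0:=D_0\times(1/4,5),\qquad R_i:=D_i\times(2^{-i-2},2^{-i}),\quad i\geqslant1.\]
They lie in $R(a,1)$, and the volume of $R_i\cap R_{i+1}$ is comparable to those of $R_i$ and $R_{i+1}$. On $R_i$ we have $d\asymp y\asymp2^{-i}$, so that $\int_{R_i}\Gamma[H]\lesssim2^{i/2}G^2$.

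Let $H_i$ be the mean of $H$ over $R_i$. By Poincar\'e's inequality and the bound $Q\leqslant9$,
\[2^{-i}b_i^2H_i^2\lesssim\int_{R_i}\frac{QH_i^2}{d^2}\lesssim\int_{R_i}\frac{QH^2}{d^2}+4^i\int_{R_i}|H-H_i|^2\lesssim2^{i/2}G^2.\]
Poincar\'e's inequality also gives
\[2^{-i}|H_i-H_{i+1}|^2\lesssim\int_{R_i\cup R_{i+1}}|\nabla H|^2\lesssim2^{i/2}G^2.\]
Thus $b_i|H_i|$ and $|H_i-H_0|$ are both $\lesssim2^{3i/4}G$, and therefore so is $b_i|H_0|$. By \eqref{beta-b},
\begin{equation}\label{betaH}
\beta(a,2)\,|H_0|\lesssim\sum_{i\geqslant0}2^{-i/4}G\lesssim G.
\end{equation}

Finally, $y^{-1/2}$ is integrable on $(0,5)$. So for a.e.\ $x\in D_0$, the Cauchy--Schwarz inequality gives
\[\esssup_{0<y<5}H^2\lesssim\int_{1/4}^5H^2\,dy+\int_0^5y^{1/2}|\partial_yH|^2\,dy.\]
By Poincar\'e's inequality on $R_0$, the integral of the right-hand side over $D_0$ is $\lesssim H_0^2+G^2$. Multiplying by $\beta(a,2)^2\leqslant1$ and using \eqref{betaH} completes the proof.
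\end{proof}

\subsection{A smoothed square function}
For $i\geqslant0$, let $N_i$ be a maximal $2^{-i}$-separated subset of $A$. Let $\mathcal N$ be the set of all pairs $(a,\tau)$ with $\tau=2^{-i}$ and $a\in N_i$ for some $i$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,4]$ and $0$ on $[5,\infty)$. For a parameter $\sigma\in(0,1]$, to be chosen in Theorem~\ref{th-pos}, define
\[S(X):=\sigma\sum_{(a,\tau)\in\mathcal N}\beta(a,2\tau)^2\,\chi\Bigl(\frac{|x-a|}\tau\Bigr)\chi\Bigl(\frac{|y|}\tau\Bigr).\]
At a given $X$, only the scales $\tau\geqslant d(X)/15$ contribute, each with a bounded number of terms. Hence $S$ is smooth on $\R^3\setminus A$, and $S\lesssim1$ where $d\geqslant1/4$.

\begin{lemma}\label{l-S}
{\rm(i)} If $x'\in A$, $0<r\leqslant1$, and $|X-x'|\leqslant2r$, then $S(X)\geqslant\sigma J(x',r)/16$.

{\rm(ii)} If $H\in W^{1,2}(\R^3)$ has compact support in $\R^3\setminus A$, then
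\[\int H^2\bigl(|P\cdot\nabla S|+|\nabla S|^2\bigr)\,d^\theta\,dm\lesssim\sigma\int\Gamma[H]\,d^\theta\,dm.\]
\end{lemma}

\begin{proof}
(i) For each $\tau=2^{-i}\geqslant r$, choose $a\in N_i$ with $|a-x'|\leqslant\tau$. Both cutoff factors of the term $(a,\tau)$ equal $1$ at $X$. For $\tau/2\leqslant\tau'\leqslant\tau$, we have $D(x',\tau')\subset D(a,2\tau)$, and so $\beta(x',\tau')\leqslant4\beta(a,2\tau)$. Squaring, integrating with respect to $d\tau'/\tau'$, and summing over $i$ proves (i).

(ii) By symmetry, it suffices to integrate over $\{y>0\}$. All sums below are over $(a,\tau)\in\mathcal N$, and we abbreviate $\beta:=\beta(a,2\tau)$ and $R:=R(a,\tau)$. By the Cauchy--Schwarz inequality,
\[|\nabla S|^2\lesssim\sigma^2\Bigl(\sum\beta^4\tau^{-3/2}1_R\Bigr)\Bigl(\sum\tau^{-1/2}1_R\Bigr)\lesssim\sigma\sum\frac{\beta^2\,1_R}{\tau^{3/2}d^{1/2}}.\]
The horizontal part of $P$ has length at most $\rho/d^2$. Its vertical part is at most $1/y$, and the $y$-derivative of the term $(a,\tau)$ vanishes unless $y\geqslant4\tau$. Hence
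\[|P\cdot\nabla S|\lesssim\sigma\sum\beta^2\Bigl(\frac\rho{\tau d^2}+\frac1{\tau^2}\Bigr)1_R.\]
On $R$ we have $\rho\leqslant10\tau$ and $d\leqslant15\tau$, so that $\tau^{-2}\lesssim\tau^{-3/2}d^{-1/2}$. Splitting the range of integration at $y=\rho$ shows that, uniformly in $\rho\in[0,10\tau]$,
\[\int_0^{5\tau}\Bigl(\frac\rho{\tau d^2}+\frac1{\tau^{3/2}d^{1/2}}\Bigr)\Bigl(\frac dy\Bigr)^\theta dy\lesssim\frac1\tau.\]
Therefore the integral to be estimated is at most a constant times
\[\sigma\sum\frac{\beta^2}\tau\int_{D(a,5\tau)}\esssup_{0<y<5\tau}H^2\,dx\lesssim\sigma\int\Gamma[H]\sum\Bigl(\frac y\tau\Bigr)^{1/2}1_R\,dx\,dy,\]
where we have used Lemma~\ref{l-hardy}. The last sum is $\lesssim1$, because only $\tau>y/5$ occur in it. Since $d\geqslant|y|$, we have $dx\,dy\leqslant d^\theta\,dm$, and (ii) follows.
\end{proof}

\subsection{Weighted positivity}
Define
\[g:=d^\theta e^{-S},\qquad t:=\frac{2(1-\theta)}{3\theta}.\]
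Then $t/(1+t)=\delta$ and $1+t\leqslant1/\theta$.

\begin{theorem}\label{th-pos}
There is $\sigma\in(0,1]$, depending only on $\alpha$, for which the following holds. Let $W\in\mathfrak H$ be bounded and nonnegative, with compact support in $\R^3\setminus A$, and let $\int_{\{W>0\}}W^{t-1}|\nabla W|^2\,dm<\infty$. Then
\[\mathcal F(W):=\int_{\{W>0\}}\Bigl(tW^{t-1}g^{-t}|\nabla W|^2+W^t\,\nabla W\cdot\nabla(g^{-t})\Bigr)\,dm\geqslant0.\]
\end{theorem}

Formally, this says that $\cD\bigl(W,(W/g)^t\bigr)\geqslant0$.

\begin{proof}
Put $N:=W^{1+t}g^{-t}$. On $\{W>0\}$, put $\xi:=\nabla W/W$ and $\eta:=\xi-P$. By \eqref{PB}, $\nabla\log g=P+B-\nabla S$, and we have
\begin{equation}\label{F1}
\frac{\mathcal F(W)}t=\int N\bigl(|\xi|^2-\xi\cdot\nabla\log g\bigr)\,dm.
\end{equation}

Introduce the vector fields
\[Z:=-\frac{kQ}{d^2}\,(0,\,y),\quad\text{where $k:=\frac{7\theta}{10}$},\qquad V:=P-B+Z.\]
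The field $Z$ is only bounded and measurable in $x$. As it is vertical, $\Div Z$ involves no $x$-derivatives, and direct computation gives
\begin{equation}\label{divZ}
-\Div Z-P\cdot Z=\frac{kQ}{d^4}\bigl((1-\theta)\rho^2-y^2\bigr).
\end{equation}
Near the support of $W$, the horizontal part of $V$ is Lipschitz. Also, $|y|^{-\theta}V_y$ is absolutely continuous in $y$ there and vanishes at $y=0$. We may therefore integrate by parts, obtaining
\begin{equation}\label{F2}
0=\int\Div(NV)\,dm=\int N\bigl((1+t)\,\xi\cdot V-t\,V\cdot\nabla\log g+\Div V\bigr)\,dm.
\end{equation}

Divide \eqref{F2} by $1+t$ and subtract it from \eqref{F1}. This gives $\mathcal F(W)/t=\int N(\Lambda_0+\Lambda_1)\,dm$, where
\begin{align*}
\Lambda_0&:=|\xi|^2-\xi\cdot(2P+Z)+\frac{t\,V\cdot(P+B)-\Div V}{1+t},\\
\Lambda_1&:=(\xi-\delta V)\cdot\nabla S=\bigl((1-\delta)P+\eta+\delta(B-Z)\bigr)\cdot\nabla S.
\end{align*}
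Since $V\cdot(P+B)=|P|^2-|B|^2+P\cdot Z$, relations \eqref{PB}, \eqref{div}, and \eqref{divZ} yield
\begin{align*}
\Lambda_0&=|\eta|^2-\eta\cdot Z+\frac1{1+t}\Bigl(\frac{2\theta y^2Q}{d^4}-t|B|^2-P\cdot Z-\Div Z\Bigr)\\
&=\Bigl|\eta-\frac Z2\Bigr|^2+\frac{Q\,(k_1y^2+k_2\rho^2)}{(1+t)\,d^4}.
\end{align*}
Here, because $Q\leqslant9$ and $1+t\leqslant1/\theta$,
\begin{align*}
k_1&:=2\theta-k-\frac{(1+t)k^2Q}4\geqslant\theta\Bigl(2-\frac7{10}-\frac{441}{400}\Bigr)>\frac\theta6,\\
k_2&:=k(1-\theta)-t\theta^2=\frac{\theta(1-\theta)}{30}.
\end{align*}
As $|B|^2+|Z|^2\lesssim Q/d^2$, it follows that $\Lambda_0\gtrsim|\eta|^2+Q/d^2$. Applying Young's inequality to $\Lambda_1$, we get
\begin{equation}\label{Lam}
\Lambda_0+\Lambda_1\geqslant c\Bigl(|\eta|^2+\frac Q{d^2}\Bigr)-C\bigl(|P\cdot\nabla S|+|\nabla S|^2\bigr),
\end{equation}
with $c$ and $C$ independent of $\sigma$.

Now let $H:=(W/d^\theta)^{(1+t)/2}e^{tS/2}$, so that $N=H^2d^\theta$. By the assumptions on $W$, the function $H$ belongs to $W^{1,2}(\R^3)$ and has compact support in $\R^3\setminus A$. Its gradient vanishes a.e.\ on $\{W=0\}$, while on $\{W>0\}$,
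\[2\nabla H=H\bigl((1+t)(\eta-B)+t\nabla S\bigr).\]
Thus $\Gamma[H]\lesssim H^2\bigl(|\eta|^2+Q/d^2+|\nabla S|^2\bigr)$. Combining this with \eqref{Lam} and Lemma~\ref{l-S}(ii), we arrive at
\[\frac{\mathcal F(W)}t\geqslant(c-C\sigma)\int\Gamma[H]\,d^\theta\,dm,\]
with new constants $c$ and $C$, still independent of $\sigma$. It suffices to take $\sigma:=\min\{1,c/C\}$.
\end{proof}

From now on, $\sigma$ is fixed as in Theorem~\ref{th-pos}.

\section{Proofs of the main assertions}\label{sec-proofs}

\subsection{Proof of Theorem~\ref{th-cover} (unbounded $A$)}\label{sec-unb}
We begin with two reductions, valid for bounded $A$ as well. By monotone convergence, the family of discs may be taken finite. We may also assume that all $r_j\leqslant1/16$, since otherwise the sum in \eqref{cover} is $\gtrsim1$, while $\varepsilon_z^A(\R^2)\leqslant1$. Let $E:=\bigcup_jD(x_j,r_j)$.

Let $A$ be unbounded, and let $\nu$ be the normalized area measure on $D(z,1/2)$. By Section~\ref{sec-bal}(b), $\varepsilon_z^A(E)\lesssim\nu^A(E)$, so it suffices to estimate $\nu^A(E)$.

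\emph{Step 1: a Green potential.} Put $u:=U^\nu-U^{\nu^A}$ on $\R^3$. By Sections~\ref{sec-bal}(a) and~\ref{sec-ext}, $u\in\mathfrak H$ and $0\leqslant u\leqslant U^\nu\lesssim1$. The function $u$ is upper semicontinuous, vanishes on $A$, and tends to $0$ at infinity. Hence
\begin{equation}\label{comp}
\{u\geqslant s\}\text{ is a compact subset of $\R^3\setminus A$ for every $s>0$}.
\end{equation}
It follows that $u=\lim_{s\to0}(u-s)^+\in\mathfrak H_0$. By \eqref{fund},
\[\cD(u,\psi)=k_\alpha\int\psi\,d\nu\quad\text{for all $\psi\in\mathfrak H_0$}.\]

\emph{Step 2: absorption near the discs.} Fix a radial function $\varphi_0\in C_c^\infty(\R^3)$ with $0\leqslant\varphi_0\leqslant1$, equal to $1$ for $|X|\leqslant1$ and to $0$ for $|X|\geqslant2$. Define
\[\Psi(X):=\sum_j\varphi_0\Bigl(\frac{X-x_j}{r_j}\Bigr),\qquad\varphi:=\frac\Psi{1+\Psi},\qquad\Phi:=|\mathcal L\Psi|.\]
Then $0\leqslant\varphi\leqslant1$, $\varphi\geqslant1/2$ on $E$, and $\varphi=0$ on the support of $\nu$. Also
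\[\mathcal L\varphi=\frac{\mathcal L\Psi}{(1+\Psi)^2}-\frac{2|\nabla\Psi|^2}{(1+\Psi)^3}\leqslant\Phi.\]
Since $\varphi_0$ is radial, $\mathcal L\varphi_0$ is bounded, and so $\Phi\lesssim\sum_jr_j^{-2}1_{\{|X-x_j|\leqslant2r_j\}}$. The $j$th ball has $m$-measure $\asymp r_j^{3-\theta}$, and $d\leqslant4r_j$ on it. By Lemma~\ref{l-S}(i),
\begin{equation}\label{Phig}
\int\Phi g\,dm\lesssim\sum_jr_j\,e^{-\sigma J(x_j,r_j)/16}.
\end{equation}

By the Riesz representation theorem, there is $w\in\mathfrak H_0$ such that
\begin{equation}\label{w}
\cD(w,\psi)+\int\Phi w\psi\,dm=k_\alpha\int\psi\,d\nu\quad\text{for all $\psi\in\mathfrak H_0$}.
\end{equation}
Then $v:=u-w\in\mathfrak H_0$ satisfies
\begin{equation}\label{v}
\cD(v,\psi)=\int\Phi w\psi\,dm\quad\text{for all $\psi\in\mathfrak H_0$}.
\end{equation}
Testing \eqref{w} with $w^-$, and then \eqref{v} with $v^-$, shows that $0\leqslant w\leqslant u$.

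We claim that
\begin{equation}\label{absorb}
\nu^A(E)\lesssim\int\Phi w\,dm.
\end{equation}
To see this, take $\psi:=(1-\varphi)\min\{v/s,1\}$ in \eqref{v}. Dropping a nonnegative term, we obtain
\[-\int\min\{v/s,1\}\,\nabla v\cdot\nabla\varphi\,dm\leqslant\int\Phi w\,dm.\]
As $\nabla v=0$ a.e.\ on $\{v=0\}$, letting $s\to0$ gives $-\cD(v,\varphi)\leqslant\int\Phi w\,dm$. We also have
\[-\cD(w,\varphi)=\int w\,\mathcal L\varphi\,dm\leqslant\int\Phi w\,dm.\]
Adding these two inequalities and using \eqref{fund}, we get
\[\frac{k_\alpha}2\,\nu^A(E)\leqslant k_\alpha\int\varphi\,d\nu^A=-\cD(u,\varphi)\leqslant2\int\Phi w\,dm,\]
which proves \eqref{absorb}.

\emph{Step 3: use of weighted positivity.} Fix $s>0$, and let $W:=(w-s)^+$. Since $w\leqslant u$, this function is bounded, and by \eqref{comp} it has compact support in $\R^3\setminus A$. The function $g^{-t}$ is Lipschitz near that support. So for each $s'>0$ we may test \eqref{w} with
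\[\psi:=\bigl((W+s')^t-(s')^t\bigr)g^{-t}\in\mathfrak H_0.\]
Let $s'\to0$. If $t<1$, the term containing $(W+s')^{t-1}|\nabla W|^2$ converges by monotone convergence. In all other cases and terms, dominated convergence applies and the limits are finite. Hence $W$ satisfies the assumptions of Theorem~\ref{th-pos}, and
\[\mathcal F(W)+\int\Phi w\,W^tg^{-t}\,dm=k_\alpha\int W^tg^{-t}\,d\nu.\]
On the support of $\nu$ we have $d\geqslant1/4$ and $S\lesssim1$, so the right-hand side is $\lesssim1$. Since $\mathcal F(W)\geqslant0$, letting $s\to0$ gives
\[\int\Phi\,w^{1+t}g^{-t}\,dm\lesssim1.\]
By H\"older's inequality,
\[\int\Phi w\,dm\leqslant\Bigl(\int\Phi\,w^{1+t}g^{-t}\,dm\Bigr)^{1-\delta}\Bigl(\int\Phi g\,dm\Bigr)^\delta\lesssim\Bigl(\int\Phi g\,dm\Bigr)^\delta.\]
Together with \eqref{Phig} and \eqref{absorb}, this proves \eqref{cover} for unbounded $A$, with any $c_1\leqslant\sigma/16$.

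\subsection{Proof of Theorem~\ref{th-cover} (bounded $A$)}
Let $\Delta:=\diam A\in[1,\infty)$, and choose two points of $A$ at distance $\Delta$. Every $x_j$ is at distance at least $\Delta/2$ from one of them. Splitting the family in two, we may assume that $|x_j-p|\geqslant\Delta/2$ for all $j$ and some $p\in A$.

Let $x\mapsto x^*$ be the inversion with center $p$ and radius $\Delta$, so that
\begin{equation}\label{inv}
|x^*-x'^*|=\frac{\Delta^2|x-x'|}{|x-p|\,|x'-p|}.
\end{equation}
Put $M:=\max\{1,\Delta/|z-p|\}$. We claim that
\begin{equation}\label{far}
\dist(z^*,A^*)\geqslant M^2/2.
\end{equation}
Indeed, let $x\in A\setminus\{p\}$, and note that $|z-x|$, $|z-p|$, and $\Delta$ are all at least $1$. If $|z-p|\leqslant\Delta$, apply \eqref{inv} together with
\[|x-p|\leqslant|z-x|+|z-p|\leqslant2|z-x|\,|z-p|.\]
Otherwise apply \eqref{inv} with $|x-p|\leqslant\Delta$ and $|z-p|\leqslant|z-x|+\Delta\leqslant2\Delta|z-x|$.

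For $\tau\leqslant1/16$, \eqref{inv} shows that the image of $D(x_j,\tau)$ lies in $D(x_j^*,8\tau)$. The latter disc is at distance at least $\Delta/2$ from $p$, so the first and second derivatives of the inversion are bounded there by absolute constants. On that disc, the inversion thus differs by $O(\tau^2)$ from an affine map with bounded linear part. Consequently,
\[\beta(x_j,\tau)\lesssim\beta_{A^*}(x_j^*,8\tau)+\tau\quad\text{for $\tau\leqslant1/16$},\]
and hence
\[J(x_j,r_j)\lesssim1+\int_{8r_j}^{1/2}\beta_{A^*}(x_j^*,\tau)^2\,\frac{d\tau}\tau.\]

In view of \eqref{far}, we may apply the result of Section~\ref{sec-unb} to $A^*$, $z^*$, and the discs $D(x_j^*,8r_j)$, with $M^2/2\geqslant1/2$ as the unit of length. By \eqref{kelvin}, this gives
\[\varepsilon_z^A(E)\leqslant M^{2-\alpha}\,\varepsilon_{z^*}^{A^*}\Bigl(\bigcup_jD(x_j^*,8r_j)\Bigr)\lesssim M^{2-\alpha-2\delta}\Bigl(\sum_jr_j\,e^{-c_1J(x_j,r_j)}\Bigr)^\delta\]
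for some $c_1\in(0,\sigma/16]$ depending only on $\alpha$. Since $2\delta=4(2-\alpha)/(\alpha+1)>2-\alpha$, the power of $M$ is at most $1$. This completes the proof.

\subsection{Proof of Theorem~\ref{th-main}}
If $\mu\ll\varepsilon_z^A$, then at $\mu$-a.e.\ $x$ the ratio $\mu(D(x,r))/\varepsilon_z^A(D(x,r))$ has a finite positive limit as $r\to0$ \cite[Theorem~2.12]{Mat}. So we may take $\mu=\varepsilon_z^A$. For $x$ in the support of $\mu$, only small $r$ need be considered in \eqref{law}. A change of the unit of length alters $J$ by a bounded amount, so we may also assume that $\dist(z,A)\geqslant1$ and $\diam A\geqslant1$. Note that
\[0\leqslant J(x,r)-J(x,5r)\leqslant\log5\quad\text{for $r\leqslant1/5$}.\]

\emph{The upper bound.} For $K>0$, let $E_K$ consist of all $x\in A$ such that
\[\mu(D(x,r))>Kr\,e^{-c_1J(x,r)}\quad\text{for some $r\leqslant1/5$}.\]
By the $5r$-covering lemma, there are disjoint discs $D(x_j,r_j)$ of this kind such that the discs $D(x_j,5r_j)$ cover $E_K$. Then $\sum_jr_je^{-c_1J(x_j,r_j)}\leqslant1/K$. By Theorem~\ref{th-cover}, the outer $\mu$-measure of $E_K$ is $\lesssim K^{-\delta}$. Thus $\mu$-a.e.\ $x$ lies outside some $E_K$, as required.

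\emph{The lower bound.} Let $C_1:=C_0+1$, with $C_0$ as in Theorem~\ref{th-BJ}, and fix a disc $D$ of diameter $1$. We first show that
\begin{equation}\label{pack}
\sum_jr_j\,e^{-C_1J(x_j,r_j)}\lesssim1
\end{equation}
for all disjoint discs $D(x_j,r_j)$ with $x_j\in A\cap D$ and $r_j\leqslant1$.

Given an integer $M\geqslant1$, take any finite subfamily with $M-1\leqslant J(x_j,r_j)<M$, and let $F$ be its set of centers. We have $\beta_F(x_j,\tau)=0$ for $\tau\leqslant r_j$, and $\beta_F\leqslant\beta$ at all scales. By Theorem~\ref{th-BJ}, $F$ lies on a curve of length at most $C_0e^{C_0M}$. Unless $F$ is a single point, this curve has length at least $r_j$ in each disc of the subfamily. In either case, the radii in the subfamily sum to at most $C_0e^{C_0M}$. Multiplying by $e^{-C_1(M-1)}$ and summing over $M$ proves \eqref{pack}.

Now let $E'_K$ consist of all $x\in A\cap D$ such that
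\[\mu(D(x,5r))<K^{-1}r\,e^{-C_1J(x,r)}\quad\text{for some $r\leqslant1/5$}.\]
By the $5r$-covering lemma and \eqref{pack}, the outer $\mu$-measure of $E_K'$ is $\lesssim1/K$. Letting $K\to\infty$, and covering $A$ by countably many discs $D$, completes the proof.

\subsection{Proof of Theorem~\ref{th-gauss}}
Assertion (i) follows from Section~\ref{sec-bal}(b). Assertion (ii) follows from \eqref{kelvin}, because $\varepsilon_p^{A^*}\ll\varepsilon_{z^*}^{A^*}$.

If $\omega^A(\R^2)\leqslant1$, then (iii) follows from (i), (ii), and the representation of $\lambda_{A,f}$ in Theorem~\ref{th-Z}. Here we use that $c(A)<\infty$ only for bounded $A$, since an unbounded $A$ can be contracted onto a half-line.

If $\omega^A(\R^2)>1$, then $c_{A,f}<0$. Since $U^\omega=U^{\omega^A}$ on $A$, \eqref{frost} gives
\[U^{\omega^A}\leqslant U^{\lambda_{A,f}}+|c_{A,f}|\]
n.e.\ on $A$, and hence $\omega^A$-a.e. The two sides are finite and equal $\lambda_{A,f}$-a.e. By Section~\ref{sec-bal}(d), $\lambda_{A,f}\leqslant\omega^A$, and (iii) follows from (i).

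\subsection{Proof of Theorem~\ref{th-tan}}
By \eqref{law}, the upper linear density of $\mu$ is finite $\mu$-a.e. Hence $\mu\ll\cH^1$ \cite[Theorem~6.9]{Mat}. Also by \eqref{law}, $\Theta(x)=0$ at $\mu$-a.e.\ $x$ with $J(x,0)=\infty$.

The set $T$ is countably rectifiable \cite[Lemma~15.13]{Mat}, and $\mu|_T\ll\cH^1|_T$. By the density theorem for rectifiable sets \cite[Theorem~16.2]{Mat} and differentiation of measures, $\Theta$ exists, and is finite and positive, $\mu$-a.e.\ on $T$. In particular, $J(x,0)<\infty$ for $\mu$-a.e.\ $x\in T$.

We next show that $\cH^1$-a.e.\ $x\in A$ with $J(x,0)<\infty$ belongs to $T$; for curves this is due to Bishop and Jones \cite{BJ1}. Let $F$ be the intersection of $\{x\in A:J(x,0)\leqslant M\}$ with a closed disc of diameter $1$. This set is compact, because $\beta(\cdot,\tau)$ is lower semicontinuous. By Theorem~\ref{th-BJ}, it lies on a rectifiable curve.

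At $\cH^1$-a.e.\ $x\in F$, the set $F$ therefore has linear density $1$ and an approximate tangent $\ell$. So for every small $\tau$ there is $x_\tau\in F$ with
\[\tau/4\leqslant|x_\tau-x|\leqslant\tau/2,\qquad\dist(x_\tau,\ell)=o(\tau).\]
On the other hand, $\beta(x,\tau)\leqslant2\beta(x,\tau')$ for $\tau\leqslant\tau'\leqslant2\tau$. Thus $J(x,0)<\infty$ implies $\beta(x,\tau)\to0$, and $A\cap D(x,\tau)$ lies within $o(\tau)$ of some line. That line passes within $o(\tau)$ of both $x$ and $x_\tau$, so inside $D(x,2\tau)$ it stays within $o(\tau)$ of $\ell$. Hence $x\in T$.

Since $\mu\ll\cH^1$, this proves the existence of $\Theta$ and both equivalences. Finally, $\Theta=0$ holds $\mu$-a.e.\ on $A\setminus T$. By \cite[Theorem~6.9]{Mat}, $\mu|_{A\setminus T}$ vanishes on every Borel set of finite length, and so on every one of $\sigma$-finite length.

\section{Applications}\label{sec-ap}

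In Corollaries~\ref{cor-wig} and~\ref{cor-sing}, $\mu$ is any measure satisfying \eqref{ac}, for instance one of those in Theorem~\ref{th-gauss}. For compact $A$, recall that $\gamma_A/c(A)$ is the limit distribution of $n$-point configurations on $A$ of minimal Riesz energy \cite[Chapter~4]{BHS}.

\begin{corollary}\label{cor-wig}
Assume that $A$ is uniformly wiggly, that is, there are $\beta_0,r_0>0$ such that $\beta(x,r)\geqslant\beta_0$ for all $x\in A$ and $r\leqslant r_0$. Then $\mu$ is absolutely continuous with respect to the Hausdorff measure of dimension $1+c_1\beta_0^2$.
\end{corollary}

\begin{proof}
By \eqref{law}, $\limsup_{r\to0}r^{-1-c_1\beta_0^2}\mu(D(x,r))<\infty$ for $\mu$-a.e.\ $x$. It remains to apply \cite[Theorem~6.9]{Mat}.
\end{proof}

\begin{example}
Let $A$ be the von Koch curve whose generator consists of four equal segments, the middle two inclined at an angle $\phi\in(0,\pi/3]$. It is uniformly wiggly with $\beta_0\asymp\phi$, and its dimension is
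\[\frac{\log4}{\log(2+2\cos\phi)}=1+O(\phi^2).\]
So the dimension of $\gamma_A$ lies between $1+c\phi^2$ and $1+C\phi^2$, and the order $\beta_0^2$ in Corollary~\ref{cor-wig} is sharp. By Makarov's theorem, the logarithmic equilibrium measure of the same curve has dimension $1$.
\end{example}

\begin{corollary}\label{cor-sing}
The measure $\mu|_{A\setminus T}$ is singular with respect to the classical harmonic measure of every component of $A^c$.
\end{corollary}

\begin{proof}
Harmonic measure of a simply connected domain on the Riemann sphere is carried by a set of $\sigma$-finite length \cite{P}. The claim thus follows from Theorem~\ref{th-tan}.
\end{proof}

\begin{corollary}\label{cor-Lp}
If $\cH^1(A)<\infty$, then the densities of $\gamma_A$ and $\varepsilon_z^A$, $z\in A^c$, with respect to $\cH^1|_A$ belong to $L^p(\cH^1|_A)$ whenever
\[1\leqslant p<\frac{\alpha+1}{3(\alpha-1)}.\]
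\end{corollary}

\begin{proof}
Let $\mu$ be either measure. The two are comparable, by \eqref{kelvin} and Harnack's inequality. After rescaling, Theorem~\ref{th-cover} gives $\mu(E)\leqslant K\cH^1(E)^\delta$ for all Borel $E\subset A$, with $K$ independent of $E$. Taking for $E$ the set where the density exceeds $s$, we obtain $\cH^1(E)\leqslant(K/s)^{1/(1-\delta)}$. Since $1/(1-\delta)=(\alpha+1)/(3\alpha-3)$, the claim follows.
\end{proof}

\begin{remark}
We do not claim that the exponent $\delta$ is optimal. The equilibrium density of a segment behaves like the distance to the nearest endpoint raised to the power $-(\alpha-1)/2$. Hence no exponent greater than $(3-\alpha)/2$ is possible in \eqref{cover}, and Corollary~\ref{cor-Lp} fails for $p=2/(\alpha-1)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BL} B.~Bennewitz and J.\,L.~Lewis, \emph{On the dimension of $p$-harmonic measure}, Ann. Acad. Sci. Fenn. Math. \textbf{30} (2005), 459--505.

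\bibitem{BJ1} C.\,J.~Bishop and P.\,W.~Jones, \emph{Harmonic measure, $L^2$ estimates and the Schwarzian derivative}, J. Anal. Math. \textbf{62} (1994), 77--113.

\bibitem{BJ2} C.\,J.~Bishop and P.\,W.~Jones, \emph{Wiggly sets and limit sets}, Ark. Mat. \textbf{35} (1997), 201--224.

\bibitem{BHS} S.\,V.~Borodachov, D.\,P.~Hardin, and E.\,B.~Saff, \emph{Discrete Energy on Rectifiable Sets}, Springer, 2019.

\bibitem{CS} L.~Caffarelli and L.~Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations \textbf{32} (2007), 1245--1260.

\bibitem{CFR} R.~Colombo, X.~Fern\'andez-Real, and X.~Ros-Oton, \emph{The fractional Laplacian in Lipschitz domains: Dahlberg's theorem and $L^2$-solvability}, arXiv:2607.14909.

\bibitem{DO} D.~D\k{a}browski and T.~Orponen, \emph{On the logarithmic equilibrium measure on curves}, arXiv:2506.07752.

\bibitem{DFM} G.~David, J.~Feneuil, and S.~Mayboroda, \emph{Dahlberg's theorem in higher co-dimension}, J. Funct. Anal. \textbf{276} (2019), 2731--2820.

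\bibitem{DOSW} P.~Dragnev, R.~Orive, E.\,B.~Saff, and F.~Wielonsky, \emph{Riesz energy problems with external fields and related theory}, Constr. Approx. \textbf{57} (2023), 1--43; arXiv:2104.03733.

\bibitem{FJM} G.~Friesecke, R.\,D.~James, and S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. \textbf{55} (2002), 1461--1506.

\bibitem{GM} J.\,B.~Garnett and D.\,E.~Marshall, \emph{Harmonic Measure}, Cambridge Univ. Press, 2005.

\bibitem{HKM} J.~Heinonen, T.~Kilpel\"ainen, and O.~Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford Univ. Press, 1993.

\bibitem{J} P.\,W.~Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. \textbf{102} (1990), 1--15.

\bibitem{JW} P.\,W.~Jones and T.\,H.~Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. \textbf{161} (1988), 131--144.

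\bibitem{L} N.\,S.~Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.

\bibitem{LNP} J.\,L.~Lewis, K.~Nystr\"om, and P.~Poggi-Corradini, \emph{$p$ harmonic measure in simply connected domains}, Ann. Inst. Fourier \textbf{61} (2011), 689--715.

\bibitem{Mak} N.\,G.~Makarov, \emph{On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. (3) \textbf{51} (1985), 369--384.

\bibitem{Mat} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ. Press, 1995.

\bibitem{Maz} V.~Maz'ya, \emph{The Wiener test for higher order elliptic equations}, Duke Math. J. \textbf{115} (2002), 479--512.

\bibitem{P} Ch.~Pommerenke, \emph{On conformal mapping and linear measure}, J. Anal. Math. \textbf{46} (1986), 231--238.

\bibitem{Wu} J.-M.~Wu, \emph{Harmonic measures for symmetric stable processes}, Studia Math. \textbf{149} (2002).

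\bibitem{Z3} N.~Zorii, \emph{Harmonic measure, equilibrium measure, and thinness at infinity in the theory of Riesz potentials}, Potential Anal. \textbf{57} (2022), 447--472.

\bibitem{Z} N.~Zorii, \emph{Inner Riesz balayage in minimum energy problems with external fields}, arXiv:2306.12788.

\bibitem{Z2} N.~Zorii, \emph{Fractional harmonic measure in minimum Riesz energy problems with external fields}, arXiv:2311.18081.

\end{thebibliography}

\end{document}
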